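\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\numberwithin{equation}{section}

\def\cC{{\mathcal C}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cW{{\mathcal W}}
\def\ga{{\mathfrak a}}
\def\gg{{\mathfrak g}}
\def\gh{{\mathfrak h}}
\def\gn{{\mathfrak n}}
\def\gz{{\mathfrak z}}
\def\gsl{\mathfrak{sl}}
\def\gso{\mathfrak{so}}
\def\gsp{\mathfrak{sp}}
\def\gosp{\mathfrak{osp}}
\def\gev{{\mathfrak g}_{\bar 0}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\OO{{\mathbb O}}
\def\vac{{\mathbf 1}}
\def\ev{\mathrm{ev}}
\def\gr{\mathrm{gr}}

\begin{document}
\pagestyle{plain}

\title{Rational $\cW$-superalgebras of basic classical type}
\author{Claude}
\date{Autonomous unpublished manuscript}

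\begin{abstract}
Let $\gg$ be a basic classical Lie superalgebra with isotropic roots, other than $\mathfrak{psl}_{n|n}$. We call a level $k$ totally admissible if the simple ideals of $\gev$ generate simple admissible affine vertex algebras inside $L_k(\gg)$, and the Heisenberg algebra of the center of $\gev$ extends to a lattice vertex algebra. We prove that the associated variety of $L_k(\gg)$ is then the closure of a nilpotent orbit $\OO_k$, and that $\cW_k(\gg,f)$ is strongly rational for $f\in\OO_k$. This extends the rationality of exceptional $\cW$-algebras to superalgebras. We classify the totally admissible levels of $\gsl_{m|n}$ and $\gosp_{m|2n}$, and find infinite families in the exceptional types. As a corollary, we obtain series of strongly rational principal $\cW$-superalgebras in all these types, including the series for $\gosp_{2n|2n}$ conjectured by Creutzig, Kovalchuk and Linshaw.
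\end{abstract}

\maketitle

\section{Introduction}

For a simple Lie algebra $\ga$ and an admissible level $k$, the associated variety of the simple affine vertex algebra $L_k(\ga)$ is the closure of a nilpotent orbit $\OO_k$ \cite{ArI}. The simple $\cW$-algebras
\begin{equation}\label{exceptional} \cW_k(\ga,f),\qquad f\in\OO_k,\end{equation}
are called {\it exceptional}. They are lisse, that is, $C_2$-cofinite. Their rationality was conjectured in \cite{KWIV,ArI}. It was proved by Arakawa for principal $f$ \cite{ArII}, by Arakawa and van Ekeren in many further cases \cite{AvE}, and by McRae in general \cite{McII}.

Kac, Roan and Wakimoto defined $\cW_k(\gg,f)$ for Lie superalgebras $\gg$ as well \cite{KRW}. When $\gg$ has isotropic roots, the rational principal $\cW$-superalgebras that we know of were found one family at a time, through coset realizations and dualities. They belong to $\gsl_{2|1}$ \cite{Ad}, $\gsl_{n|1}$ \cite{CGN}, $\gosp_{2|2n}$ \cite{CGN,CL}, and, by the recent work \cite{CKLSS} on Ito's conjecture, $\gsl_{n+1|n}$. From their study of generalized parafermions, Creutzig, Kovalchuk and Linshaw predicted rational series for $\gosp_{2n|2n}$; see Conjecture 1.1 of \cite{CKL}. On the affine side, admissible modules for superalgebras are studied in \cite{GK,GS,LW}. In this paper we prove a general analogue of the rationality of \eqref{exceptional}.

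\subsection{Totally admissible levels}
Throughout, $\gg$ is one of
$$\gsl_{m|n}\ (m>n\geq 1),\qquad \gosp_{m|2n}\ (m\geq 2,\ n\geq 1),\qquad D(2,1;\alpha),\qquad F(4),\qquad G(3).$$
In the first two cases we normalize the invariant form by $(\epsilon_i,\epsilon_i)=1=-(\delta_i,\delta_i)$, where the $\epsilon_i$ belong to $\gsl_m$ or $\gso_m$. Then $h^\vee=m-n$ and $h^\vee=m-2n-2$, respectively. We put $\psi=k+h^\vee$ and assume $\psi\neq0$.

The even part $\gev$ is the sum of its center $\gz$, of dimension at most one, and its simple ideals $\ga$. Each $\ga$ gives a homomorphism
\begin{equation}\label{evenmap} V^{k_\ga}(\ga)\rightarrow L_k(\gg),\qquad k_\ga=2k/(\theta_\ga,\theta_\ga),\end{equation}
where $\theta_\ga$ is the highest root of $\ga$. We call $k$ {\it totally admissible} if the following hold.
\begin{enumerate}
\item[(T1)] For every $\ga$, the level $k_\ga$ is admissible and the image of \eqref{evenmap} is simple.
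\item[(T2)] If $\gz\neq0$ and $k\neq 0$, the Heisenberg algebra generated by $\gz$ extends inside $L_k(\gg)$ to a rank one lattice vertex operator algebra.
\end{enumerate}
For such $k$, set $\OO_k=\prod_\ga\OO_{k_\ga}\subseteq\gev$. Our main result, Theorem \ref{main}, states that {\it the associated variety of $L_k(\gg)$ is $\overline{\OO}_k$, and $\cW_k(\gg,f)$ is strongly rational for $f\in\OO_k$.}

Theorem \ref{levels} makes the hypothesis explicit. With $s=m-2n$, $u\geq1$, and all fractions nonzero and in lowest terms, the totally admissible levels in the classical types are exactly
\begin{equation}\label{list}
\begin{split}
\gsl_{m|n}:&\qquad \psi=\frac{m-n}{u};\\
\gosp_{m|2n}:&\qquad \psi=\frac{s-2}{u}\ \ (u\text{ odd}),\qquad \psi=\frac{s-1}{u},\qquad \psi=\frac{s}{u}\ \ (u\text{ even}).
\end{split}
\end{equation}
The levels with $\psi=h^\vee/u$ in this list are the boundary admissible ones. For the exceptional types we give infinite families, which we do not claim to be complete.

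The proof uses neither characters nor a classification of modules. We show that the reduction of $V^k(\gg)$ with respect to $\gev$ alone agrees with $\cW^k(\gg,f)$ up to free fermions. This is related to the decoupling of free fields \cite{GoS}, to the translation theorem of \cite{ACF}, and to the work \cite{SX} on finite $\cW$-superalgebras. It follows that in the twisted sector where odd fields have no zero modes, the Zhu algebra of $\cW_k(\gg,f)$ is controlled by the algebras \eqref{exceptional} for $\gev$. This sector is a spectral flow of the untwisted one, and rationality then follows from McRae's recent rigidity theorem \cite{McIII}. To find the levels we combine odd reflections with Enright functors, a method due to Gorelik--Kac and Gorelik--Serganova \cite{GK,GS}.

\subsection{Applications}
The orbit $\OO_k$ is principal when $u$ is large. For example, the principal $\cW$-superalgebra
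$$\cW_k(\gsl_{m|n}),\qquad k=-(m-n)+\frac{m-n}{u},\qquad u\geq m,\quad \gcd(u,m-n)=1,$$
is strongly rational for all $m>n\geq1$. There are similar series for every $\gosp_{m|2n}$ and in the exceptional types; see Corollary \ref{principal}. For $\gosp_{2n|2n}$, the first series in \eqref{list} proves Conjecture 1.1 of \cite{CKL}, and the second gives the other series predicted there; see Corollary \ref{ckl}. In each case the even, integer weight subalgebra is a strongly rational vertex operator algebra, so its modules form a modular tensor category.

\section{Vertex superalgebras}

Our vertex superalgebras are graded by weights in $\frac12\Z$, with no relation assumed between weight and parity. Homomorphisms preserve both. Let $\sigma$ be the parity automorphism, let $\tau$ act by $(-1)^{2\Delta}$ in weight $\Delta$, and put
$$G=\langle\sigma,\tau\rangle,\qquad \zeta=\sigma\tau.$$
Let $\bar R_A$ be the quotient of $A/C_2(A)$ by the ideal generated by its odd part. It is a Poisson algebra, and the associated variety is $X_A=\mathrm{Specm}\,\bar R_A$. A strongly finitely generated $A$ is lisse if and only if $\dim\bar R_A<\infty$, and it is quasi-lisse if $X_A$ has finitely many symplectic leaves. A conformal vertex superalgebra is of {\it CFT type} if its weights are nonnegative and $A_0=\C\vac$. We call it {\it strongly rational} if it is also simple, self-dual and lisse, and its weak $g$-twisted modules are completely reducible for every $g\in G$.

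Suppose that the weights of $A$ are bounded below. In a $\zeta$-twisted module $M$, the modes of even fields shift weights by integers, and those of odd fields by elements of $\frac12+\Z$. The corresponding Zhu algebra $Z(A)$ \cite{DSK} is a quotient of the even part of $A$. It acts by zero modes on the space $\Omega(M)$ of vectors killed by all weight-lowering modes. Its relations include ones with leading term $a_{(-2)}b$ for all even $a,b$, and $a_{(-1)}b$ for all odd $a,b$. So for a homomorphism $A\rightarrow B$ of such algebras, induction on weight gives
\begin{equation}\label{zhuonto}
\bar R_A\rightarrow\bar R_B\ \text{ is onto}\quad\Longrightarrow\quad Z(A)\rightarrow Z(B)\ \text{ is onto}.
\end{equation}
If $A$ is purely even, $Z(A)$ is its Ramond twisted Zhu algebra.

Next we recall what we need about a simple Lie algebra $\ga$ with lacing number $r^\vee$, at a rational level $k$ with denominator $q$. If $\gcd(q,r^\vee)=1$, let $\vartheta$ be the highest root and $q'=q$. Otherwise let $\vartheta$ be the highest short root and $q'=q/r^\vee$. The integral root system of $k\Lambda_0$ has a base consisting of the simple roots of $\ga$ and
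\begin{equation}\label{gamma}\gamma=q'\delta-\vartheta.\end{equation}
The level is admissible if and only if $(k\Lambda_0+\hat\rho)(\gamma^\vee)>0$.

\begin{enumerate}
\item[(A1)] For admissible $k$, the maximal ideal of $V^k(\ga)$ is generated by a singular vector of weight $s_\gamma(k\Lambda_0+\hat\rho)-\hat\rho$ \cite{KWI}. Ordinary $L_k(\ga)$-modules are completely reducible, and their highest weights $\mu$ satisfy $(\mu+\hat\rho)(\gamma^\vee)>0$ \cite{ArIII}.
\item[(A2)] Let $H$ be the degree zero Drinfeld--Sokolov cohomology for $f$, and $S_f$ the Slodowy slice. Then $H$ is exact on the Kazhdan--Lusztig category, and the natural map
$$H(M)\rightarrow \big(M/t^{-2}\ga[t^{-1}]M\big)\otimes_{\C[\ga^*]}\C[S_f]$$
is onto. For $M=V^k(\ga)$ it induces $\bar R_{\cW^k(\ga,f)}\cong\C[S_f]$ \cite{ArI,DSK}. These statements and their proofs apply equally to semisimple $\ga$, with one level for each simple ideal.
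\item[(A3)] For admissible $k$, the variety $X_{L_k(\ga)}=\overline{\OO}_k$ consists of the $y\in\ga$ with $y^{2q'}=0$ on the simple module of highest weight $\vartheta$. If $f\in\overline{\OO}_k$, then $H(L_k(\ga))$ is nonzero and has associated variety $S_f\cap\overline{\OO}_k$ \cite{ArI}. If $f\in\OO_k$, then $Z(\cW_k(\ga,f))$ is finite-dimensional and semisimple \cite[Main Theorem 1]{AvE}.
\end{enumerate}

For vertex operator algebras the next lemma is a case of Miyamoto's theorem \cite{Mi}; see also \cite{R}. We include a proof that covers superalgebras.

\begin{lemma}\label{orbifold}
Let $A$ be a simple lisse vertex superalgebra of CFT type, and let $A=A^+\oplus A^-$ be the eigenspace decomposition of an involution fixing the conformal vector. Then $A^+$ is simple and lisse.
\end{lemma}

\begin{proof}
An ideal $I$ of $A^+$ generates an ideal of $A$ that meets $A^+$ in $I$, so $A^+$ is simple. Assume $A^-\neq0$. The products $a_{(n)}b$ with $a,b\in A^-$ span an ideal of $A$ together with $A^-$, so they span $A^+$. Put $C^\pm=A^+_{(-2)}A^\pm$.

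Fix homogeneous $a_1,\dots,a_r\in A^-$, where $r=3$ or $4$, and let $N$ bound their orders of locality. For a homogeneous functional $\xi$ vanishing on $C^+\oplus C^-$,
$$P=\prod_{i<j}(z_i-z_j)^N\ \xi\big(a_1(z_1)\cdots a_r(z_r)\vac\big)$$
is a homogeneous polynomial, whose degree differs from the weight of $\xi$ by a constant. For $c\in A^+$, the series $\xi\circ c(z)$ has no positive powers of $z$. Substitute $z_i=z_j+w$ and use associativity to replace $a_i(z_i)a_j(z_j)$ by $(a_i(w)a_j)(z_j)$, placed on the left. This shows that $P$ has degree at most $4N$ in $z_j$ for fixed $w$, that is, $(\partial_i+\partial_j)^{4N+1}P=0$. Since $r\geq3$, the operators $\partial_i+\partial_j$ span all constant vector fields. Hence $\deg P\leq4Nr$, and $P=0$ when the weight of $\xi$ is large. Writing $\vac$ as a sum of products of two elements of $A^-$, we conclude that
\begin{equation}\label{nilp}\partial^na\in C^-,\qquad a_{(-n)}b\in C^+\qquad\text{for }a,b\in A^-\text{ and }n\gg0.\end{equation}

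By skew-symmetry, $C_2(A)\cap A^-\subseteq C^-+\partial A^-$. As $A$ is lisse, $A^-/C^-$ is a finitely generated $\C[\partial]$-module. By \eqref{nilp} it is finite-dimensional, so $A^-=E+C^-$ with $E$ graded and finite-dimensional.

Let $c\in A^+$ and $a,b\in A^-$. Modulo $C^+$, the element $(c_{(-2)}a)_{(n)}b$ is a combination of the $a_{(n-2-j)}(c_{(j)}b)$, and $a_{(n)}(c_{(-2)}b)$ is a combination of the $(c_{(j)}a)_{(n-2-j)}b$, with $j\geq0$. In both cases the sum of the weights of the two factors drops. By induction, $A^+/C^+$ is spanned by the $a_{(n)}b$ with $a,b$ in a basis of $E$. By \eqref{nilp}, only finitely many of these are nonzero in $A^+/C^+$.
\end{proof}

The following is a version for superalgebras of the rationality criterion of \cite{McII}.

\begin{thm}\label{criterion}
Let $A$ be a simple, self-dual, lisse vertex superalgebra of CFT type. Suppose that
\begin{enumerate}
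\item $\zeta=e^{2\pi iJ_{(0)}}$ for an even $J\in A_1$ with $J_{(0)}$ semisimple,
\item $Z(A)$ acts semisimply on $\Omega(M)$ for every weak $\zeta$-twisted module $M$.
\end{enumerate}
Then $A$ and $A^G$ are strongly rational.
\end{thm}

\begin{proof}
By Lemma \ref{orbifold}, applied twice, $A^G$ is a simple lisse vertex operator algebra of CFT type. It is self-dual because $L_1A_1=0$. McRae proved that the category $\cC$ of grading-restricted generalized modules of any such algebra is a finite, possibly nonsemisimple, modular tensor category \cite{McIII,McII}. Such a category is unimodular. Hence every indecomposable projective object is injective and has socle isomorphic to its head; see Sections 6.1, 6.4 and 8.10 of \cite{EGNO}.

The eigenspaces $A^\chi$, $\chi\in\widehat G$, are simple currents with $A^\chi\boxtimes A^{\chi'}\cong A^{\chi\chi'}$ \cite{McI}. Their monodromies define commuting involutions of the identity functor of $\cC$. So the subcategory $\cC'$ where they are trivial is a direct summand of $\cC$, and it contains $A^G$. Induction $X\mapsto\bigoplus_\chi A^\chi\boxtimes X$ identifies $\cC'$ with the category of $\widehat G$-graded $A$-modules lying in $\cC$ \cite{CKM}. Applying spectral flow along $J$ \cite{Li}, we obtain an equivalent category $\cM$ of $\widehat G$-graded $\zeta$-twisted modules, on which $L_0$ acts locally finitely. The graded components of a simple object of $\cM$ are simple weak $A^G$-modules, so they are ordinary \cite{ABD}.

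Suppose $\cM$ has a nonprojective simple object. Among the weights of all such objects choose $h$ with least real part. Let $S$ be such an object with weight $h$, and $P$ its projective cover. No composition factor of $P$ is projective, since it would split off. So the generalized weight space $P_h$ lies in $\Omega(P)$. By (2), the surjection $P_h\rightarrow S_h$ of $Z(A)$-modules splits. Taking the degree-preserving component of a splitting, we get a graded submodule $N\subseteq P_h$ mapping isomorphically to $S_h$. Then $N$ generates $P$, so $P$ is spanned by the spaces $a_{(n)}N$ with $a\in A$, and $P_h=N$. But the socle of $P$ lies in the kernel of $P\rightarrow S$, and it has the weight $h$ because it is isomorphic to $S$. This is a contradiction.

Thus $\cC'$ is semisimple and the unit object of $\cC$ is projective. By rigidity $\cC$ is semisimple. So $A^G$ is strongly rational, and its weak modules are completely reducible \cite{ABD}. Finally, let $M'\subseteq M$ be weak $g$-twisted $A$-modules, $g\in G$. Averaging an $A^G$-linear projection $M\rightarrow M'$ over the isomorphisms $A^\chi\boxtimes M\cong M$ gives an $A$-linear projection.
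\end{proof}

\section{Reduction along the even part}

In this section $k$ is arbitrary. Fix an $\gsl_2$-triple $(e,2x,f)$ in $\gev$, allowing $f=0$. Let $\gg(j)$ be the $j$-eigenspace of $\mathrm{ad}\,x$, and let $X_a\in\gg(j_a)$ be a homogeneous basis of $\gn=\bigoplus_{j>0}\gg(j)$. We call an index $a$ even or odd according to the parity of $X_a$.

The complex $C$ of \cite{KRW} is generated by $V^k(\gg)$, neutral fields $\Phi_a$ for $j_a=\frac12$, and ghosts $\varphi^a,\varphi_a$. Currents in $\gg(j)$ have weight $1-j$, and $\Phi_a,\varphi^a,\varphi_a$ have weights $\frac12,j_a,1-j_a$. The differential is $d=Q_{(0)}$, where
$$Q=\sum_a\pm\varphi^a\big(X_a+\Phi_a-(f,X_a)\big)+\frac12\sum_{a,b,c}\pm c_{ab}^c\,\varphi_c\varphi^a\varphi^b .$$
Here $\Phi_a=0$ if $j_a\neq\frac12$, the $c_{ab}^c$ are the structure constants of $\gn$, and the signs depend only on parities. By Section 4 of \cite{KWIII}, the cohomology $\cW^k(\gg,f)$ lies in degree zero. It is freely generated by fields of weight $1+j$ corresponding to bases of the spaces $\gg^f\cap\gg(-j)$.

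Keeping only the even indices gives a complex $(C_0,d_0)$, which still contains all of $V^k(\gg)$. Its degree zero cohomology is $H(V^k(\gg))$, where from now on $H$ is the functor of (A2) for $[\gev,\gev]$. Let $F'$ be the free fermion algebra generated by the $\Phi_a$ with $a$ odd. Let $F$ be the free fermion algebra with a conjugate pair of generators $\eta^a,\eta_a$, of weights $j_a,1-j_a$, for each odd $a$. Its weights are bounded below and its weight spaces are finite-dimensional.

\begin{thm}\label{decouple}
There is an isomorphism $H(V^k(\gg))\otimes F'\cong\cW^k(\gg,f)\otimes F$ of graded vertex superalgebras.
\end{thm}

\begin{proof}
We use the following observation twice. Let $D$ be an even derivation of a filtered vertex superalgebra $A$, acting on $\gr^rA$ as the scalar $r$. Suppose $A$ is a union of $D$-stable subspaces on each of which the filtration is finite. Then $D$ is diagonalizable, and its eigenspaces give an isomorphism of vertex superalgebras $\gr\,A\cong A$.

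The Lie superalgebra $\gn$ acts by derivations on $\mathrm{Hom}_{U(\gn_{\bar0})}(U(\gn),\C)$. This is a Grassmann algebra on generators $\eta^a$ of $x$-degree $-j_a$, for $a$ odd. We may choose them so that $X_a$ acts as $\sum_cP_a^c(\eta)\,\partial/\partial\eta^c$ with $P_a^c(0)=\delta_a^c$. By homogeneity,
\begin{equation}\label{triangular}P_a^c\ \text{ involves only those }\eta^b\text{ with }j_b<j_c.\end{equation}
So the fields $r_a=\sum_cP_a^c(\eta)\eta_c\in F$ have no double contractions, and they satisfy the operator products of $V^0(\gn)$. Replacing $X_a$ by $X_a+r_a$ in $Q$ gives a field $Q_F$, whose zero mode $d_F$ is a differential on $C\otimes F$. We compute $A=H^0(C\otimes F,d_F)$ in two ways.

First, let $C_-\subseteq C$ be the subcomplex of \cite{KWIII} generated by the $\varphi^a$, the $\Phi_a$, and the ghost-corrected currents for $\bigoplus_{j\leq0}\gg(j)$. It has finite-dimensional weight spaces and cohomology $\cW^k(\gg,f)$. Clearly $C_-\otimes F$ is stable under $d_F$. As in \cite{KWIII}, the creation modes of the $\varphi_a$ and $d_F\varphi_a$ span an acyclic differential graded Lie superalgebra $\mathfrak p$. The map $U(\mathfrak p)\otimes(C_-\otimes F)\rightarrow C\otimes F$ is an isomorphism of complexes, since the new terms $r_a$ in $d_F\varphi_a$ do not affect its associated graded map for the PBW filtration. Hence $A=H^0(C_-\otimes F,d_F)$.

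Grade $F$ by $x$-degree, with $\eta_a$ in degree $j_a$. Then $d_F-d$ strictly raises this degree. The associated decreasing filtration is finite on each weight space of $C_-\otimes F$, and the first page of its spectral sequence is $\cW^k(\gg,f)\otimes F$, in cohomological degree zero. Thus $\gr\,A\cong\cW^k(\gg,f)\otimes F$. The $x$-degree is the zero mode of the weight one field $\sum_aj_a\eta_a\eta^a\in F$. Lift this field to $A$, and let $D$ be the zero mode of the lift. The observation gives $A\cong\cW^k(\gg,f)\otimes F$.

Second, write $C\otimes F=C_0\otimes F'\otimes K$, where $K$ is generated by $\eta^a,\eta_a,\varphi^a,\varphi_a$ for $a$ odd. Let $E$ be the derivation that vanishes on $C_0\otimes F'$, and for odd $a$ acts by $1/j_a$ on $\eta^a,\varphi^a$ and by $-1/j_a$ on $\eta_a,\varphi_a$. Use \eqref{triangular} and the fact that $c_{ab}^c\neq0$ implies $j_a,j_b<j_c$. They show that every term of $Q_F$ has positive $E$-degree, except the terms defining $d_0$ and the terms $\pm\varphi^a\eta_a$. The latter define a Koszul differential $d_K$ on $K$, whose cohomology is $\C$.

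For suitable signs, the odd derivation $\kappa=\sum_{a\text{ odd}}\pm j_a^{-1}(\eta^a\varphi_a)_{(0)}$ satisfies $[d_K,\kappa]=E$ and $[d_0,\kappa]=0$. So $D=[d_F,\kappa]$ commutes with $d_F$, and $D-E$ strictly raises the $E$-degree. To check finiteness, define an auxiliary conformal grading in which all currents, $\varphi_a$ and $\eta_a$ have degree $1$, the $\Phi_a$ have degree $\frac12$, and $\varphi^a,\eta^a$ have degree $0$. The vectors of fixed weight and bounded auxiliary degree form a finite-dimensional space stable under $d_F$, $\kappa$ and $E$.

The observation now yields an automorphism $\Psi$ of $C\otimes F$ with $D=\Psi E\Psi^{-1}$, such that $\Psi-1$ strictly raises the $E$-degree. It preserves weight and cohomological degree. The operator $\Psi^{-1}d_F\Psi$ commutes with $E$, so it equals its component of $E$-degree zero, which is $d_0+d_K$. Therefore $A\cong H(V^k(\gg))\otimes F'$.
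\end{proof}

Let $S_f=f+\gev^e$. Restrict the even currents to $S_f$ and send all other generators of $C_0$ to zero. This gives a homomorphism $\bar R_{C_0}\rightarrow\C[S_f]$ that kills $d_0$ of each generator. It therefore induces $\ev:\bar R_{H(V^k(\gg))}\rightarrow\C[S_f]$.

\begin{cor}\label{sameR}
Both maps $\bar R_{\cW^k(\gev,f)}\rightarrow\bar R_{H(V^k(\gg))}\xrightarrow{\ \ev\ }\C[S_f]$ are isomorphisms.
\end{cor}

\begin{proof}
The composite is an isomorphism by (A2). By Theorem \ref{decouple}, the middle algebra is $\bar R_{\cW^k(\gg,f)}\cong S(\gev^f)$, which has the same finite graded dimensions as $\C[S_f]$.
\end{proof}

\section{Embeddings}

We now turn (T1) and (T2) into calculations with roots. Let $\gh_{\mathbb R}$ be the real form of a Cartan subalgebra of $\gg$ on which the roots are real. The {\it walls} $\alpha(y)=j$, for $\alpha$ a root and $j\in\Z$, divide it into alcoves.

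Given $\xi\in\gh_{\mathbb R}$, choose a small generic $y_0$ such that $\alpha(\xi)>0$ implies $\alpha(y_0)>0$. Let $\rho$ be the Weyl vector of $\gg$ for the positive system defined by $y_0$. The ray $y_0+t\xi$, $t\geq0$, meets walls one at a time. Define a weight $\Lambda\in\gh^*$ along the ray, starting from $\Lambda=\rho$. At a wall $\beta(y)=j$ with $\beta$ isotropic and $j\geq1$,
\begin{equation}\label{jump}\text{replace }\Lambda\text{ by }\Lambda-\beta\quad\text{if}\quad(\Lambda,\beta)=j\psi.\end{equation}
We call this a {\it jump}. In all other cases $\Lambda$ is unchanged. Every jump decreases $\Lambda(\xi)$.

\begin{thm}\label{embed}
\begin{enumerate}
\item Let $\ga$ be a simple ideal of $\gev$ with $k_\ga$ rational, and let $\vartheta,q'$ be as in \eqref{gamma}. Take $\xi=\vartheta^\vee$ and stop just before the wall $\vartheta(y)=q'$. Then {\rm(T1)} holds for $\ga$ if and only if
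\begin{equation}\label{ineq}\frac{2q'\psi}{(\vartheta,\vartheta)}>\Lambda(\vartheta^\vee).\end{equation}
\item Let $\gz=\C z$, where the odd roots take the values $\pm1$ on $z$, and take $\xi=z$. Then {\rm(T2)} holds if and only if $\Lambda=\rho+N\psi\,(z,\cdot)$ at some integer time $t=N\geq1$.
\end{enumerate}
\end{thm}

\begin{proof}
The alcove of $y$ defines a triangular decomposition of $\widehat\gg$, in which $\alpha+j\delta$ is positive if $\alpha(y)+j>0$. Crossing a wall is a reflection in the corresponding simple root $\beta'$. The Weyl vector $\hat\rho_y$ changes by $+\beta'$ if $\beta'$ is isotropic, and by $-\beta'$ otherwise. Write $L_y(\lambda)$ for the simple module of highest weight $\lambda$. We move $L_k(\gg)=L_{y_0}(k\Lambda_0)$ along the ray by two operations.

At an isotropic wall we keep the module. By the rule for odd reflections, $\lambda+\hat\rho_y$ increases by $\beta'$ if it is orthogonal to $\beta'$, and is unchanged otherwise. For $\beta'=j\delta-\beta$, this is \eqref{jump}.

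At a nonisotropic wall, suppose that $\lambda$ is nonintegral for the corresponding $\gsl_2$. We apply the Enright functor for this $\gsl_2$. By \cite{GS}, in the nonintegral case it is an equivalence of abelian categories, it commutes with restriction to subalgebras containing the $\gsl_2$, and it acts on simple highest weight modules by the shifted reflection. We then twist by the inner automorphism of $\widehat\gg$ that realizes the reflection. The result is a simple highest weight module for the next alcove, with the same $\lambda+\hat\rho_y$. Under both operations, $\lambda+\hat\rho_y$ has level $\psi$ and finite part $\Lambda$, and $\lambda-k\Lambda_0$ stays in the root lattice.

(1) Until it stops, the ray lies in the open fundamental chamber of the integral root system of $\widehat\ga$, and it meets no wall of another simple ideal. So each wall it crosses is of one of the two kinds above. Let $\cS$ be the set of weights $\mu+\hat\rho^{\,\ga}_y$, where $\mu$ runs over the highest weights of the simple highest weight $\widehat\ga$-subquotients of $L_y(\lambda)$, and $\hat\rho^{\,\ga}_y$ is the Weyl vector of $\widehat\ga$. Neither operation changes $\cS$.

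In the last alcove, $\gamma$ is a simple root of $\widehat\ga$, and $\gamma$ or $\gamma/2$ is a simple root of $\widehat\gg$. Thus $\hat\rho_y(\gamma^\vee)$ is $1$ or $\frac12$. As $\lambda(\gamma^\vee)\in\Z$, inequality \eqref{ineq} says exactly that $\lambda(\gamma^\vee)\geq0$.

If this holds, $L_y(\lambda)$ is integrable for the $\gsl_2$ of $\gamma$, so $\nu(\gamma^\vee)>0$ for all $\nu\in\cS$. The vacuum of $L_k(\gg)$ shows that $\cS$ contains the shifted highest weight $\nu_0$ of $V^{k_\ga}(\ga)$. Hence $k_\ga$ is admissible, and $s_\gamma\nu_0\notin\cS$. So the singular vector in (A1) maps to zero in $L_k(\gg)$, which is (T1). Conversely, (T1) and (A1) give $\nu(\gamma^\vee)>0$ for all $\nu\in\cS$. Applying this to the highest weight vector of the last module gives $\lambda(\gamma^\vee)\geq0$.

(2) Only isotropic walls occur, so the module is always $L_k(\gg)$. The triangular decomposition at time $N$ is the image of the initial one under spectral flow along $Nz$, and its Weyl vector has finite part $\rho+Nh^\vee(z,\cdot)$. The condition on $\Lambda$ thus says that $\lambda$ has finite part $Nk(z,\cdot)$. Equivalently, $L_k(\gg)$ is isomorphic, up to parity, to its spectral flow along $Nz$. This is automatic if $k=0$, so assume $k\neq0$.

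Let $\cH$ be the Heisenberg algebra of $\gz$. The operator $L_{-1}-L_{-1}^{\cH}$ is unaffected by the flow. Its kernel is a vertex subalgebra, whose part of $z$-charge zero is $\cH$. If $L_k(\gg)$ is invariant under the flow, the parts of this kernel with charge in $2Nk(z,z)\Z$ are single Fock modules. Their sum is even, and has no zero divisors because $L_k(\gg)$ is simple. So it is a lattice vertex operator algebra \cite{LX}. Conversely, a lattice as in (T2) is generated by some $Nz$, and $N$ is an integer because $L_k(\gg)$ has vectors of charge one. After the flow, the vector $e^{Nz}$ is killed by $L_{-1}$, so it generates a copy of $L_k(\gg)$.
\end{proof}

\begin{thm}\label{levels}
\begin{enumerate}
\item The totally admissible levels of $\gsl_{m|n}$ and $\gosp_{m|2n}$ are exactly those in \eqref{list}.
\item For $F(4)$ and $G(3)$, the levels with $\psi=h^\vee/u$, $u\geq1$ and $\gcd(u,6)=1$ are totally admissible.
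\item For $D(2,1;\alpha)$, a level is totally admissible if the three $k_\ga$ are $\frac1a$, $\frac1b$, $-\frac1{a+b}$ for positive integers $a,b$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) A totally admissible level is rational, so write $\psi=p/u$ in lowest terms with $u\geq1$. For isotropic $\beta$ we always have $(\Lambda,\beta)\in\Z$. So jumps occur only at walls with $u\,|\,j$.

In the cases of the following table, all isotropic walls crossed have $j\leq u/2$. Hence $\Lambda=\rho$, and \eqref{ineq} takes the form in the last column. For $\gso_4$, the third row applies to both simple ideals.
$$\begin{array}{l|l|c|c|l}
\ga&\text{case}&\vartheta&q'&\text{inequality}\\ \hline
\gsl_m&&\epsilon_1-\epsilon_m&u&p>m-n-1\\
\gsl_n&n\geq2&\delta_1-\delta_n&u&-p>n-m-1\\
\gso_m&m\geq4,\text{ with }m\text{ even or }u\text{ odd}&\epsilon_1+\epsilon_2&u&p>s-3\\
\gso_m&m\text{ odd},\ u\text{ even}&\epsilon_1&u/2&p>s-2\\
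\gsp_{2n}&uk\text{ even}&2\delta_1&u&-p/2>-s/2\\
\gsp_{2n}&uk\text{ odd},\ n\geq2&\delta_1+\delta_2&u&-p>-s-1
\end{array}$$
Two cases remain.

For $\ga=\gso_3$ and $u$ odd, we have $\vartheta=\epsilon_1$, $q'=u$ and $\rho(\vartheta^\vee)=s-2=1-2n$. The left side of \eqref{ineq} is $2p$. Order the coordinates so that $\delta_1(y_0)>\dots>\delta_n(y_0)>0$. The walls crossed with $j=u$ are those of $\epsilon_1+\delta_i$ for $i=1,\dots,n$, in this order, and $(\rho,\epsilon_1+\delta_i)=i-2n$. A jump at one of them forces a jump at the next. So if $1-2n\leq p\leq-n$, there are $1-n-p$ jumps and $\Lambda(\vartheta^\vee)=2p-1$. Otherwise there are none. Hence \eqref{ineq} holds exactly when $p\geq s-2$, as in the third row.

For $\ga=\gsp_2$ and $uk$ odd, we have $\vartheta=2\delta_1$, $q'=2u$ and $\rho(\vartheta^\vee)=-s/2\leq0$. The left side of \eqref{ineq} is $-p$. Let $l=\lfloor m/2\rfloor>s/2$. The walls crossed with $j=u$ are those of $\delta_1+\epsilon_i$ for $i=1,\dots,l$, and $(\rho,\delta_1+\epsilon_i)=s+1-i$. Again a jump forces the next. If $s-l<p\leq s$, there are $l-s+p$ jumps and $\Lambda(\vartheta^\vee)=-p-l+s/2$. Otherwise there are none. Hence \eqref{ineq} holds exactly when $p\leq s$, as in the last row.

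For $\gosp_{m|2n}$ we have $uk=p-u(s-2)$. If $m\geq3$, these inequalities give exactly the levels in \eqref{list}, and there is no center. For $\gsl_{m|n}$ with $n\geq2$ they give $p=m-n$. For $\gsl_{m|1}$ they give $p\geq m-1$, and for $\gosp_{2|2n}$ they give $p\leq s-1$.

It remains to impose (T2). By \eqref{jump}, the weight $\Lambda$ at time $uN$ for $\psi=p/u$ equals the weight at time $N$ for $\psi=p$. So it is enough to verify the listed levels for $u=1$. For $p=h^\vee$ this is the case $k=0$. For $\gosp_{2|2n}$ and $p=s-1$ it is the case $k=1$. The algebra $L_1(\gosp_{2|2n})$ is the integer weight part of the product of one $bc$-system and $n$ $\beta\gamma$-systems \cite{KWII}, and it contains the lattice algebra $V_{2\Z}$. Finally, for $\beta(z)=1$ the numbers $(\rho,\beta)$ lie in $[0,m-1]$ for $\gsl_{m|1}$, and in $[s-2,0]$ for $\gosp_{2|2n}$. So if $p>m-1$ or $p<s-2$, respectively, there are no jumps and (T2) fails.

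(2) The numbers $h_\ga=2h^\vee/(\theta_\ga,\theta_\ga)$ are $3,-2$ for the ideals $\gso_7,\gsl_2$ of $F(4)$, and $2,-\frac32$ for the ideals $G_2,\gsl_2$ of $G(3)$. Thus $k_\ga=h_\ga(1-u)/u$ has denominator $u$, and $\vartheta=\theta_\ga$, $q'=u$. Every root other than $\pm\vartheta$ takes a value $0$ or $\pm1$ on $\vartheta^\vee$, so
$$\rho(\vartheta^\vee)=\tfrac14\,\mathrm{str}(\mathrm{ad}\,\vartheta^\vee)^2-1=h_\ga-1.$$
The left side of \eqref{ineq} is $h_\ga$, and jumps only decrease the right side.

(3) Scale the form so that $\psi=k=1$. The even roots $2\epsilon_1,2\epsilon_2,2\epsilon_3$ then have square lengths $2a,2b,-2(a+b)$, and we may assume $a\leq b$. For each ideal $\rho(\vartheta^\vee)=-1$. For the first two, the left side of \eqref{ineq} is $1$. For the third it is $-1$, so we need one jump. Take $\epsilon_1(y_0)>\epsilon_2(y_0)>0$, so that $\rho=\epsilon_1+\epsilon_2-\epsilon_3$, and let $\beta=\epsilon_1-\epsilon_2+\epsilon_3$. Then $(\rho,\beta)=a$, and the wall $\beta(y)=a$ comes before the wall $2\epsilon_3(y)=a+b$. So a jump occurs there or earlier.
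\end{proof}

\section{Some rational $\cW$-superalgebras}

We first check hypothesis (1) of Theorem \ref{criterion}. The next lemma fails for $\mathfrak{psl}_{n|n}$ with $f$ principal.

\begin{lemma}\label{inner}
For every $\gsl_2$-triple $(e,2x,f)$ in $\gev$, there is a semisimple $v\in\gev$ centralizing it, such that $\mathrm{ad}(x+v)$ has eigenvalues in $\Z$ on $\gev$ and in $\frac12+\Z$ on $\gg_{\bar1}$.
\end{lemma}

\begin{proof}
As $\gg_{\bar1}$ generates $\gg$, only the second condition needs checking. For $\gsl_{m|n}$, let $v$ act on each Jordan block by $0$ or $\frac12$, so that $x+v$ has eigenvalues in $\Z$ on $\C^m$ and in $\frac12+\Z$ on $\C^n$. Then subtract a scalar to make the supertrace zero. For $\gosp_{m|2n}$, the multiplicity spaces of the even-dimensional blocks in $\C^m$ and of the odd-dimensional blocks in $\C^{2n}$ are symplectic. Let $v$ act on them with eigenvalues $\pm\frac12$, and by zero on the other multiplicity spaces.

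In the exceptional types, $\gg_{\bar1}$ is $(\C^2)^{\otimes3}$, $\C^2\otimes\C^7$ or $\C^2\otimes\C^8$. The preceding case gives eigenvalues $\pm\frac12$ on each $\C^2$. It remains to get integer eigenvalues on $\C^7$ for $G_2$, and on $\C^8$ for $\gso_7$. In $G_2$, take $v=0$ for the three even orbits. For the two orbits of root vectors, take half the coroot of an orthogonal root. In $\gso_7$ we need $x+v\in\Z^3$ with even coordinate sum. For the Jordan types $[7]$, $[5,1^2]$ and $[1^7]$ we can obtain $(3,2,1)$, $(2,1,1)$ and $0$. For $[3^2,1]$, $[3,2^2]$, $[3,1^4]$ and $[2^2,1^3]$ we can obtain a permutation of $(1,1,0)$.
\end{proof}

\begin{thm}\label{main}
Let $k$ be a totally admissible level for $\gg$.
\begin{enumerate}
\item For $f\in\overline{\OO}_k$, the simple $\cW$-superalgebra $\cW_k(\gg,f)$ is quasi-lisse.
\item The associated variety of $L_k(\gg)$ is $\overline{\OO}_k$.
\item For $f\in\OO_k$, both $\cW_k(\gg,f)$ and its even, integer weight subalgebra are strongly rational.
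\end{enumerate}
\end{thm}

\begin{proof}
Let $f\in\overline{\OO}_k$, with components $f_\ga$. Write $\cW=\cW_k(\gg,f)$ and $B=\cW\otimes F$. Every ideal of $\cW^k(\gg,f)\otimes F$ has the form $I\otimes F$, so this algebra has a unique maximal graded ideal, with quotient $B$. Theorem \ref{decouple} therefore gives a homomorphism
$$\pi:H(V^k(\gg))\rightarrow B$$
that kills every proper graded ideal. By Corollary \ref{sameR}, the induced map $\bar R_{\cW^k(\gev,f)}\rightarrow\bar R_B=\bar R_{\cW}$ is onto.

By (T1), $L_k(\gg)$ contains $U=\bigotimes_\ga L_{k_\ga}(\ga)$. By (A1), there is a $U$-linear projection $L_k(\gg)\rightarrow U$. It induces an $H(U)$-linear projection $H(L_k(\gg))\rightarrow H(U)$. Since $H(U)\neq0$ by (A3), exactness shows that $H(L_k(\gg))$ is a nonzero quotient of $H(V^k(\gg))$. So $\pi$ factors through it.

Let $N$ be the kernel of $H(U)\rightarrow\bigotimes_\ga\cW_{k_\ga}(\ga,f_\ga)$. The ideal it generates in $H(L_k(\gg))$ is spanned by the $a_{(n)}b$ with $a\in N$. The projection maps this ideal into $N$, so it is proper, and $\pi$ kills it. Let $V_\Gamma$ be the lattice algebra of (T2), or $\C$ if there is none. It lies in the double commutant of its Heisenberg subalgebra, so it commutes with $U$ and consists of cocycles. We obtain a homomorphism
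\begin{equation}\label{key}\cR=V_\Gamma\otimes\bigotimes_\ga\cW_{k_\ga}(\ga,f_\ga)\rightarrow B\qquad\text{such that }\ \bar R_{\cR}\rightarrow\bar R_B\ \text{ is onto.}\end{equation}
By (A3), $X_{\cW}$ is a closed Poisson subvariety of $S_f\cap\overline{\OO}_k$. This proves (1). For $f=0$ it gives $X_{L_k(\gg)}\subseteq\overline{\OO}_k$.

Now let $f\in\OO_k$. Let $I$ be the maximal ideal of $V^k(\gg)$, and $\bar I$ its image in $\C[\gev^*]$, which defines $X_{L_k(\gg)}$. By (A2), $\ev$ maps $H(I)$ onto the restriction of $\bar I$ to $S_f$. Since $\pi$ kills $H(I)$ and $\bar R_B\neq0$, Corollary \ref{sameR} shows that this restriction is a proper graded ideal of $\C[S_f]$. It therefore vanishes at $f$. As $X_{L_k(\gg)}$ is closed and invariant under conjugation, (2) follows.

For (3), note that $S_f\cap\overline{\OO}_k=\{f\}$, so $\cW$ is lisse. It is simple and of CFT type. Its weight one fields $J^w$ correspond to the elements $w\in\gg$ centralizing the triple. For these we have $(w,x)=0$, and $\mathrm{str}_{\gg(j)}\mathrm{ad}\,w=0$ because $\gg(j)$ is a self-dual module for the centralizer. So the $J^w$ are primary \cite{KRW,KWIII}, and $\cW$ is self-dual.

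Take $v$ as in Lemma \ref{inner}. The generators of $\cW^k(\gg,f)$ can be chosen to be eigenvectors of $J^v_{(0)}$, with the eigenvalues of $\mathrm{ad}\,v$ on $\gg^f$. On each of them $e^{2\pi iJ^v_{(0)}}$ agrees with $\zeta$. This is hypothesis (1) of Theorem \ref{criterion}.

By (A3) and the rationality of lattice vertex operator algebras, $Z(\cR)$ is semisimple. By \eqref{key} and \eqref{zhuonto}, so is $Z(B)$. Again by \eqref{zhuonto}, $Z(\cW)\rightarrow Z(B)$ is onto. The $\zeta$-twisted Fock module $F^\zeta$ of $F$ has a one-dimensional lowest weight space. For any weak $\zeta$-twisted $\cW$-module $M$, tensoring with this space embeds the $Z(\cW)$-module $\Omega(M)$ in $\Omega(M\otimes F^\zeta)$. On the latter, $Z(\cW)$ acts through its semisimple quotient $Z(B)$. This is hypothesis (2), and Theorem \ref{criterion} gives (3).
\end{proof}

\begin{cor}\label{principal}
The principal $\cW$-superalgebra $\cW_k(\gg)$ is strongly rational at the levels of Theorem \ref{levels}, provided that $u\geq m$ for $\gsl_{m|n}$, $u\geq\max(m,2n)$ for $\gosp_{m|2n}$, $u\geq7$ for $F(4)$ and $G(3)$, and $a,b\geq2$ for $D(2,1;\alpha)$.
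\end{cor}

\begin{proof}
By (A3), $\OO_{k_\ga}$ is the principal orbit when $q'$ exceeds the height of $\vartheta$. The stated bounds ensure this for every $\ga$.
\end{proof}

We end with the series predicted in \cite{CKL}. There the level of $\gosp_{2n|2n}$ is given in terms of a level $\kappa$ of $\gso_{2n+1}$, through an expected realization as a coset of central charge $3n\kappa/(\kappa+2n-1)$. In our normalization, $\cW_k(\gosp_{2n|2n})$ has central charge $3n+3n(2n-1)\psi$. Matching central charges, the relation between the two levels reads $\psi=-1/(\kappa+2n-1)$.

\begin{cor}\label{ckl}
Let $\kappa$ be a positive integer, or let $\kappa=-(2n-2)+\frac12(2n+2r-1)$ for an integer $r\geq0$. Then $\cW_k(\gosp_{2n|2n})$ is strongly rational for $\psi=-1/(\kappa+2n-1)$. In particular, Conjecture 1.1 of \cite{CKL} holds, with its level normalized as above.
\end{cor}

\begin{proof}
Here $s=0$. In the first case $\psi=(s-1)/u$ with $u=\kappa+2n-1$. In the second, $\psi=(s-2)/u$ with $u=2n+2r+1$ odd. In both cases $u\geq2n$, so Corollary \ref{principal} applies.
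\end{proof}

\end{document}
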